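# The club principle is consistent with Suslin's Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if ZFC is consistent, then so is ZFC + ♣ + "every Aronszajn tree is special". Hence ♣ does not imply the existence of a Suslin tree, which answers a question of Juhász. The forcing conditions are measures on countable approximations to specializations.

## 1. Introduction

Ostaszewski's principle ♣ [11] says that there are cofinal sets $A_\delta\subseteq\delta$, for limit $\delta<\omega_1$, such that every uncountable subset of $\omega_1$ contains some $A_\delta$ (equivalently, stationarily many). The conjunction of ♣ and CH is equivalent to ♢. How much of ♢ survives in ♣ alone? Džamonja and Shelah [4] showed that ♣ lacks the robustness of ♢ under small changes of definition; see also [8]. The best-known form of the problem is Juhász's question:

> Does ♣ imply that there is a Suslin tree?

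The following was known.

- ♣ is consistent with ¬CH (Shelah), and with large values of several cardinal invariants [2, 6, 7].
- CH is consistent with "every Aronszajn tree is special" (Jensen; see [3]). In such a model ♣ fails.
- ♣ does yield a Suslin tree if $\operatorname{cov}(\mathcal M)>\aleph_1$ (Miyamoto) or if $\operatorname{cof}(\mathcal M)=\aleph_1$ (Brendle); see [2].

A negative answer was claimed in [5], but that proof has not stood, and Garti and Shelah [7] describe the problem as open. Nothing from [5] is used here.

**Theorem 1.** Assume ♢ and $2^{\aleph_1}=\aleph_2$. There is a cardinal-preserving forcing $P$ which forces that ♣ holds, every Aronszajn tree is special, $\mathfrak d=\aleph_1$, and $2^{\aleph_0}=\aleph_2$.

In particular, $\operatorname{cof}(\mathcal M)$ cannot be replaced by $\mathfrak d$ in Brendle's theorem.

Call a nonempty tree of finite increasing sequences of countable ordinals *wide* if every node has uncountably many immediate successors. The principle ♣ will follow from this property of $P$.

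**Theorem 2.** Suppose $p^*\in P$ forces that $\tau\subseteq\omega_1$ is uncountable. There is a wide tree in $V$ such that, for each of its branches $\langle\beta_n:n<\omega\rangle\in V$, some extension of $p^*$ forces $\{\beta_n:n<\omega\}\subseteq\tau$.

**Method.** A condition is a random partial specialization. Up to a countable partition, it consists of a fixed *thin* set and a remainder that meets each chain with small probability. Dense sets can be met by *light* extensions, which add only such a remainder (§4). Forcing a prescribed ordinal into $\tau$ costs a thin set. We show that this can be done infinitely often with the union of the costs still thin (§§6–8). The main tool is a convexity lemma (§5), which transfers a property of all light extensions to arbitrary extensions.

Pure extensions and reflection into elementary submodels were used to preserve ♣ in [4, 6], and our argument follows that general pattern. Specialization by conditions that leave many alternatives open appears, with creatures, in [10].

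## 2. The forcing

Throughout, $V\models ♢+2^{\aleph_1}=\aleph_2$.

### Trees

A *standard tree* is an Aronszajn tree $T$, with many roots allowed, whose $\alpha$th level is $\{\alpha\}\times\omega$, and in which nodes on nonzero limit levels are determined by their predecessors. Every Aronszajn tree embeds in a standard one: insert nodes at limit levels and take $\omega$ disjoint copies.

Let $U=\omega_1\times\omega\times\omega$. A standard tree $T$ orders $U=T\times\omega$ as $\omega$ disjoint copies of $T$. The *colour* of $(t,k)$ is $k$. Put ${\downarrow}u=\{v:v\le u\}$. For $S\subseteq U$, the sets $S^{<\alpha}$ and $S^{\ge\alpha}$ are defined by height, and $\pi_\alpha(S)$ is the projection of $S^{\ge\alpha}$ to level $\alpha$.

A set $S$ is *thin* if it has no infinite chain and every $\pi_\alpha(S)$ is finite. Thin sets form an ideal. Two sets are *orthogonal* if no member of one is comparable with a member of the other. We use the lemma of Baumgartner, Malitz and Reinhardt [1], combined with $\omega_1\to(\omega_1,\omega)^2$:

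**Fact.** If $D_\gamma$ is a finite subset of level $\gamma$ of an Aronszajn tree for uncountably many $\gamma$, then infinitely many of the $D_\gamma$ are pairwise orthogonal.

A set $x\subseteq U$ is *closed* if, whenever the heights of $x^{<\delta}$ are cofinal in a limit $\delta<\omega_1$, every $t\in\{\delta\}\times\omega$ has $(t,k)\in x$ for some $k$.

A nonzero finite measure $\mu$ on the subsets of some $U^{<\beta}$, $\beta<\omega_1$, is *$(\alpha,n,\varepsilon)$-good* if there is a thin $S\subseteq U^{\ge\alpha}$ such that $S\subseteq y$ for almost all $y$ and, for every $u$ of colour $<n$,
$$\mu\big(y^{\ge\alpha}\setminus S\text{ meets }{\downarrow}u\ \big|\ y^{<\alpha}\big)\le\varepsilon\quad\text{a.e.}$$
In bounds of this kind it suffices, by monotone convergence, to consider the countably many $u\in U^{<\beta}$.

### Measures

A *box* is a function $a:\omega_2\to\omega_1$ with countable support. Boxes are ordered pointwise. Let $\Omega_a$ be the compact metrizable space of sequences $x=(x_\xi)$ with $x_\xi\subseteq U^{<a(\xi)}$. We write $x{\restriction}\zeta$ for the restriction to coordinates below $\zeta$, and $y{\restriction}a$ for the restriction to a smaller box. The same notation is used for marginals. Sets and functions on $\Omega_a$ are also regarded as sets and functions on $\Omega_b$ for $b\ge a$.

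Measures are finite Borel measures, $\|\cdot\|$ is the total variation norm, and $\le$ is the usual order of measures. We write $p|A$ for a restriction and $fp$ for the measure with density $f$. Conditional laws are always Borel versions. A *padding* of a measure on $\Omega_a$ is the same measure regarded on $\Omega_b\supseteq\Omega_a$, so the new levels are empty.

For nonzero measures $q$ on $\Omega_b$ and $p$ on $\Omega_a$, write $q\preceq p$ if:

- $a\le b$ and $q{\restriction}a\ll p$;
- for every $\zeta$ and $q$-almost every $y$, the $q$-conditional law of $x=y{\restriction}a$ given $y{\restriction}\zeta$ is absolutely continuous with respect to the $p$-conditional law of $x$ given $x{\restriction}\zeta$.

This relation is transitive and is preserved by ${\restriction}\zeta$. On a fixed box, $q\ll p$ implies $q\preceq p$, and a sum of measures $\preceq p$ is $\preceq p$. If $q\preceq p$ concentrates on $\{f>0\}$, then $q\preceq fp$.

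If $s\preceq p{\restriction}\xi$ lives on coordinates below $\xi$, define $s\otimes p$ by sampling those coordinates from $s$, and the others from the conditional law of $p$. Then $s\otimes p\preceq s,p$.

### Conditions

We define forcings $(P_\lambda,\preceq)$ for $\lambda\le\omega_2$ by recursion, proving Lemmas 2.2 and 2.3 along the way. Each $P_\xi$ adds a generic point $X=(X_\zeta)_{\zeta<\xi}$. We choose a $P_\xi$-name $\dot T_\xi$ for a standard tree; §4 shows, using only the earlier names, that $P_\xi$ preserves $\omega_1$. All tree notions at coordinate $\xi$ refer to $\dot T_\xi$.

Let $p(\xi)$ be the $P_\xi$-name for the conditional law of $x_\xi$ given $x{\restriction}\xi$, evaluated at $X$. In the same way, Borel sets and functions of $x{\restriction}(\xi+1)$ become sets and functions of $x_\xi$ in $V^{P_\xi}$. Such a set $A$ is *$(\alpha,n,\varepsilon)$-good for $p$* if $p{\restriction}\xi$ forces that $p(\xi)|A$ is zero or $(\alpha,n,\varepsilon)$-good.

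**Definition 2.1.** $P_\lambda$ consists of the nonzero measures $p$, on boxes $a$ with support in $\lambda$, such that for every $\xi<\lambda$:

1. $p{\restriction}\xi\in P_\xi$, and $x_\xi$ is almost surely closed;
2. for all $\alpha<\omega_1$, $n<\omega$ and $\varepsilon>0$, almost all of $\Omega_{a\restriction(\xi+1)}$ can be partitioned into countably many Borel sets that are $(\alpha,n,\varepsilon)$-good for $p$.

Put $P=P_{\omega_2}$.

**Lemma 2.2.** Let $q$ be a measure on coordinates $\le\xi$ with $q{\restriction}\xi\in P_\xi$. Suppose there is $M$ such that for all $\alpha,n,\varepsilon$ there are a measure $\rho\ge q$ with $\|\rho\|\le M$ and a Borel $\omega$-valued function $o$ for which $q{\restriction}\xi$ forces the following.

> There are a $q(\xi)$-conull Borel set $Y$ and thin sets $S_j\subseteq U^{\ge\alpha}$ such that $S_{o(y)}\subseteq y$ on $Y$ and, for all $u$ of colour $<n$,
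> $$\rho(\xi)\big(y\in Y\text{ and }y^{\ge\alpha}\setminus S_{o(y)}\text{ meets }{\downarrow}u\ \big|\ y^{<\alpha},o\big)\le\varepsilon\quad\text{a.e.}$$

Then for every nonzero $q'\ll q$ and all $\alpha,n,\varepsilon$, every countable Borel partition can be refined, modulo a null set, to a countable partition into sets that are $(\alpha,n,\varepsilon)$-good for $q'$.

*Proof.* By exhaustion, it suffices to find a good positive subset of a given $q'$-positive set $B$. Shrink $B$ so that $dq'/dq\le M'$ on $B$. Apply the hypothesis with $t^2$ in place of $\varepsilon$, where $Mt<q'(B)$ and $M't\le\varepsilon$. Let $h$ be the $\rho$-conditional expectation of $1_B\,dq'/d\rho$ given $(y{\restriction}\xi,\,y_\xi^{<\alpha},\,o)$.

We have $q'(B\cap\{h\le t\})\le Mt$, so $A=B\cap\{h>t\}\cap\{o=j\}$ is positive for some $j$. For $q'|A$ and $S_j$, the conditional probability in the definition of goodness is at most $M't^2/t\le\varepsilon$. ∎

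The hypothesis holds for $q=p{\restriction}(\xi+1)$ whenever $p$ is a condition: take $\rho=q$.

**Lemma 2.3.** $P_\lambda$ is closed under passing to nonzero absolutely continuous measures, under countable sums of finite mass on one box, and under padding. If $p\in P_\lambda$, $s\in P_\xi$ and $s\preceq p{\restriction}\xi$, then $s\otimes p\in P_\lambda$. Hence $P_\xi$ is a complete suborder of $P_\lambda$, with projection $p\mapsto p{\restriction}\xi$.

*Proof.* The first assertion follows from Lemma 2.2. Goodness of $A$ for $q$ depends only on $q|A$. For a sum, partition the space into sets on each of which the sum is absolutely continuous with respect to one summand, and apply the first assertion. Padding does not change any $p(\zeta)$, and passing to $s\otimes p$ does not change $p(\zeta)$ for $\zeta\ge\xi$. So, by induction on $\zeta$, the old partitions still work. ∎

For a Borel set $A$, the conditions concentrated on $A$ or on its complement are dense. A condition concentrated on a countable union has an extension concentrated on one of its terms. So a generic filter $G$ determines a point $X$ such that $X{\restriction}a\in A$ if and only if some member of $G$ concentrates on $A$.

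If $p\in G$, then $X$ avoids all $p$-null Borel sets coded in $V$, and $p|A\in G$ whenever $X{\restriction}a\in A$. Almost-everywhere identities between conditional laws and densities therefore hold at $X$. In particular, if $q\preceq p$, then $q{\restriction}\xi$ forces that the marginal of $q(\xi)$ is absolutely continuous with respect to $p(\xi)$.

## 3. Light extensions and limits

The *cuts* of a finite $E\subseteq\lambda$ are $0$, $\lambda$, and the ordinals $\xi,\xi+1$ for $\xi\in E$. The intervals $[\eta,\zeta)$ between consecutive cuts are its *blocks*.

A *kernel* from $a$ to $b\ge a$ assigns to each $x\in\Omega_a$, in a Borel way, a probability measure $\kappa_x$ on $\{y\in\Omega_b:y{\restriction}a=x\}$. Write $p\kappa=\int\kappa_x\,dp(x)$. The kernel is *$E$-adapted* if it samples the blocks in increasing order, using for $[\eta,\zeta)$ a law that depends only on $y{\restriction}\eta$ and $x{\restriction}\zeta$. These block laws are regarded as part of the kernel.

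Adapted kernels compose block by block, also along $\omega$-sequences. At every cut $\zeta$:

$$\text{under }p\kappa,\text{ the law of }x\text{ given }y{\restriction}\zeta\text{ is the }p\text{-law of }x\text{ given }x{\restriction}\zeta.\tag{3.1}$$

Conversely, by disintegration, a measure with marginal $p$ that satisfies (3.1) at all cuts is $p\kappa$ for some $E$-adapted $\kappa$.

For $\xi\in E$, substituting $X$ for $y{\restriction}\xi$ in the law of the block $\{\xi\}$ gives a kernel $\kappa^\xi$ in $V^{P_\xi}$. We have $(p\kappa)(\xi)=p(\xi)\kappa^\xi$.

**Definition 3.1.** Let $e=(E,n,\varepsilon)$, let $\kappa$ be an $E$-adapted kernel from $a$ to $b$, and let $q$ be a condition with box $\ge b$. For $\xi\in E$, let $S_\xi$ name a Borel map $y\mapsto S_\xi(y)\subseteq U$. We say that $\kappa$ is *$e$-light on $q$ off $S$* if, for each $\xi\in E$, the condition $q{\restriction}\xi$ forces that there is a Borel set $Y$, conull for the marginal of $q(\xi)$ on $b(\xi)$, such that
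$$\kappa^\xi_x\{y\in Y:\ y\setminus(x\cup S_\xi(y))\text{ meets }{\downarrow}u\}\le\varepsilon$$
for all $x$ and all $u$ of colour $<n$. We omit "off $S$" when $S$ is empty. We call $\varepsilon$ the *cost*.

An *$e$-extension* of $p$ is a condition $q=p\kappa\preceq p$ with $\kappa$ $e$-light on $q$.

Lightness persists when $q$ is strengthened, or when $E$ or $n$ is decreased. Costs add under finite or infinite composition: intersect the sets $Y$.

For $q=p\kappa$, lightness simply says that $q(\xi)(y\setminus x\text{ meets }{\downarrow}u\mid x)\le\varepsilon$ almost everywhere. The $e$-extensions of $p$ are closed under padding. They are also closed under convex combinations on a common box. Indeed, (3.1) is a linear condition, and the conditional law at $\xi$ of a mixture of the $q_i$ is a mixture of those $q_i(\xi)$ for which $q_i{\restriction}\xi$ is in the generic filter.

Now suppose that $r_m$ are conditions on boxes $a_m$ such that:

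- $r_{m+1}\preceq r_m$, $\ r_{m+1}\le r_m\kappa_m$, and $\inf_m\|r_m\|>0$;
- $\kappa_m$ is $E_m$-adapted, the $E_m$ increase, and their union contains the support of $b=\sup_m a_m$.

Let $\kappa_{m,\infty}=\kappa_m\kappa_{m+1}\cdots$. The measures $r_m\kappa_{m,\infty}$ decrease to a nonzero measure $r$ on $\Omega_b$, the *limit*. A *completion* $\hat r$ is obtained by fixing $n_0$ and adding, at each $\xi$ in the support of $b$, the nodes $(b(\xi),i,n_0+i)$ for $i<\omega$.

**Lemma 3.2.** We have $\hat r\preceq r\preceq r_m$ for all $m$. Moreover, $\hat r$ is a condition provided the following holds. For every $\xi$ in the support of $b$, every $n,\varepsilon$ and all large $m$, there is a countably valued Borel function $o$ on $\Omega_{a_m\restriction(\xi+1)}$ such that every $s\in P_\xi$ with $s\preceq r{\restriction}\xi$ forces:

> $(*)$ There are an $r(\xi)$-conull Borel set $Y$ and thin sets $S_j\subseteq U^{\ge a_m(\xi)}$ such that $S_{o(y)}\subseteq y$ on $Y$ and, for all $x$ and all $u$ of colour $<n$,
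> $$(\kappa^\xi_{m,\infty})_x\{y\in Y:\ y\setminus(x\cup S_{o(y)})\text{ meets }{\downarrow}u\}\le\varepsilon.$$

*Proof.* Any $\zeta$ divides the support of $b$ in the same way as a cut of some $E_k$ with $k\ge m$. Since $r\le r_k\kappa_{k,\infty}$, (3.1) gives the clause of $r\preceq r_k$ at $\zeta$. Combining it with $r_k\preceq r_m$ gives the clause of $r\preceq r_m$ at $\zeta$. Clearly $\hat r\preceq r$, and $\hat r$ concentrates on closed sets.

We check Definition 2.1(2) by induction on $\xi$, using Lemma 2.2 with $M=\|r_0\|$. If $\alpha\ge b(\xi)$, the added nodes of height $\ge\alpha$ and colour $<n$ form the required thin set.

Otherwise take $m$ large, with $\xi\in E_m$ and $a_m(\xi)\ge\alpha$. Refine $o$ to an $(\alpha,n,\varepsilon)$-good partition for $r_m$. Let $\rho$ be the completion of $r_m\kappa_{m,\infty}$, restricted to coordinates $\le\xi$. On each piece use the union of its thin set for $r_m$, the set $S_j$, and the added nodes of colour $<n$. The conditional probability in Lemma 2.2 is then at most $2\varepsilon$. ∎

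A *fusion* is a sequence $\langle p_m\rangle$ in which $p_{m+1}$ is an $e_m$-extension of $p_m$, where $e_m=(F_m,n_m,\varepsilon_m)$, the $F_m$ increase and cover all supports, $n_m\nearrow\infty$, and $\sum\varepsilon_m<\infty$. For a fusion, $(*)$ holds with $S_j=\emptyset$. So the completion of its limit is a condition, and is an $(F_0,n_0,\sum\varepsilon_m)$-extension of $p_0$.

## 4. Simulating the generic filter by light extensions

A *functional below $q$* is a function $\ell$ on the conditions $r\preceq q$ that is additive on each box, is invariant under padding, and satisfies $0\le\ell(r)\le\|r\|$. Such a function is positively homogeneous, and $|\ell(r)-\ell(r')|\le\|r-r'\|$.

A condition *reads* a name for a real if it forces that the name equals $h(X)$, for some Borel function $h$ on its box.

**Lemma 4.1.** Let $\lambda\le\omega_2$.

**(A)** For each finite $E\subseteq\lambda$ there is a $P_\lambda$-name $\mathcal U$ for an ultrafilter on the ground-model sets of conditions of mass 1, containing $\{s:s\preceq p,\ \|s\|=1\}$ for every $p\in G$, with the following property. Suppose $\ell$ is a functional below $q$, and $q$ reads $\lim_{\mathcal U}\ell$ by a function $h$ with values in $[0,1]$. Then for all $n$ and all $\varepsilon,\theta>0$ there is an $(E,n,\varepsilon)$-extension $q'$ of $q$ with
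$$\Big|\ell(q')-\int h\,dq\Big|<\theta.$$

**(B)** Given $q$, $e$ and countably many dense open sets, there is an $e$-extension $q'$ of $q$ such that, for each of these sets $D$, almost all of the space of $q'$ is partitioned into countably many Borel sets $A$ with $q'|A\in D$. In particular, any name for a real is read by some $e$-extension of $q$.

*Proof.* We use induction on $\lambda$. The case $\lambda=0$ is trivial.

**Proof of (A).** Let $[\eta,\lambda)$ be the last block, and let $\mathcal U_\eta$ be given by (A) for $\eta$ and $E\cap\eta$. In $V[G]$, choose an ultrafilter $\mathcal V$ on $G$ containing all sets $\{r\in G:r\preceq p\}$ with $p\in G$. Define $\mathcal U$ by
$$\lim_{\mathcal U}f=\lim_{r\to\mathcal V}\ \lim_{s\to\mathcal U_\eta}f(s\otimes r)$$
for bounded $f\in V$.

Let $q$ have box $a$; we may assume $\|q\|=1$. For $r\preceq q$, the map $\ell_r(s)=\ell(s\otimes r)$ is a functional on $P_\eta$ below $r{\restriction}\eta$.

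Work in $V[G_\eta]$, where $q{\restriction}\eta\in G_\eta$. Let $\mathcal R=\{r\preceq q:r{\restriction}\eta\in G_\eta\}$. For $r\in\mathcal R$, let $r^\circ$ be the conditional law of the last block at $X$. Let $\mathcal C$ be the set of these laws, identified with their paddings.

By Lemma 2.3, $\mathcal C$ is closed under finite rational mixtures. Also, every probability measure absolutely continuous with respect to $r^\circ$ is $r'^\circ$ for some $r'\preceq r$ in $\mathcal R$. To see this, write its density as an almost-everywhere limit of rational step functions. By (B) for $\eta$, some $s\in G_\eta$ below $r{\restriction}\eta$ reads that sequence and forces that its limit is a probability density. Multiply $s\otimes r$ by the resulting Borel density.

Put $L(r^\circ)=\lim_{\mathcal U_\eta}\ell_r$. If $\|r^\circ-r'^\circ\|<t$, then $\|s\otimes r-s\otimes r'\|\le t$ for all $s$ of mass 1 below some member of $G_\eta$. So $L$ is well defined and 1-Lipschitz on $\mathcal C$. It respects rational mixtures. Put $\mu=q^\circ$, and regard $h$ as a function of the last block.

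*Claim.* There is $\nu\in\mathcal C$ with marginal $\mu$ such that $|L(\nu)-\int h\,d\mu|<\theta/2$ and, if $\eta\in E$,
$$\nu(y\setminus x\text{ meets }{\downarrow}u\mid x)\le\varepsilon\quad\text{a.e., for all }u\text{ of colour}<n.$$

*Proof of the Claim.* Fix $t>0$ with $6t<\theta/2$. If $\eta\in E$, then $\lambda=\eta+1$, and for $\gamma>a(\eta)$ we let $q_\gamma$ be $q$ padded to height $\gamma$ at $\eta$. If $\eta\notin E$, let $q_\gamma=q$. For fixed $\gamma$, call $r\in\mathcal R$ *accurate* if $r\preceq q_\gamma$ and $|L(r^\circ)-\int h\,dr^\circ|<t$.

Every $\mu$-positive set $B$ carries $r^\circ$ for some accurate $r$. Indeed, choose a closed rational interval $I$ of length $<t$ and $r_0\preceq q_\gamma$ in $\mathcal R$ such that $r_0$ concentrates on $\{h\in I\}$ and $r_0^\circ$ on $B$. Extend $G_\eta$ to a generic $G\ni r_0$. There $\lim_{r\to\mathcal V}L(r^\circ)=h(X)\in I$, so some $r\preceq r_0$ in $G$ is accurate.

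Consider the densities, in $L^1(\mu)$, of the marginals of the laws $r^\circ$ with $r$ accurate. Their closed convex hull contains 1. Otherwise Hahn–Banach gives $g\in L^\infty(\mu)$ and $c>0$ with $\int g\,dr^\circ\ge\int g\,d\mu+c$ for all accurate $r$. This fails for an $r^\circ$ carried by $\{g<\int g\,d\mu+c\}$.

So there is a finite rational mixture $\nu_\gamma$ of such laws whose marginal is $f_\gamma\mu$, with $\|f_\gamma-1\|_1<t$. Then $|L(\nu_\gamma)-\int h\,d\mu|<2t$. If $\eta\notin E$, take
$$\nu=\min(1,1/f_\gamma)\,\nu_\gamma+(1-f_\gamma)^+\mu .$$

Suppose $\eta\in E$. Restrict $\nu_\gamma$ to finitely many disjoint $(\gamma,n,\varepsilon/2)$-good pieces carrying mass $>1-t$, and multiply by $\min(1,1/f_\gamma)$. The result $\nu'_\gamma$ has marginal $\le\mu$ and is within $2t$ of $\nu_\gamma$. Let $D_\gamma$ be the projection to level $\gamma$ of the union of the thin sets of these pieces.

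By the Fact, choose $\gamma_1,\dots,\gamma_k$, with $k\ge2/\varepsilon$, for which the $D_{\gamma_i}$ are pairwise orthogonal. Let $\nu$ be $\frac1k\sum_i\nu'_{\gamma_i}$ plus the padding of the missing part of $\mu$. Then $\nu\in\mathcal C$, and $\nu$ is within $4t$ of $\frac1k\sum_i\nu_{\gamma_i}$. This gives the estimate for $L(\nu)$.

Under $\nu_\gamma$ we have $y\setminus x=y^{\ge\gamma}$. A node $u$ of colour $<n$ lies above a member of $D_{\gamma_i}$ for at most one $i$. For every other $i$ and every Borel set $C$, goodness gives
$$\nu'_{\gamma_i}(x\in C\text{ and }y\setminus x\text{ meets }{\downarrow}u)\le\tfrac\varepsilon2\,\mu(C).$$
The $\nu$-measure of this event is therefore at most $(\frac\varepsilon2+\frac1k)\mu(C)\le\varepsilon\mu(C)$. The Claim is proved.

Return to $V$. By (B) for $\eta$, there are an $(E\cap\eta,n,\varepsilon/2)$-extension $s_0$ of $q{\restriction}\eta$, a partition $(A_i)$, and conditions $r_i\preceq q$ such that $s_0|A_i\preceq r_i{\restriction}\eta$ and $s_0|A_i$ forces that $r_i^\circ$ satisfies the Claim. After padding the last block, put $r=\sum_i(s_0|A_i)\otimes r_i$.

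Then $s_0$ forces that $\lim_{\mathcal U_\eta}\ell_r$ is within $\theta/2$ of $\mathbb E_q[h\mid x{\restriction}\eta](X)$. Apply (B) for $\eta$ to read this limit, and then (A) for $\eta$. We get an $(E\cap\eta,n,\varepsilon/2)$-extension $s$ of $s_0$ with $|\ell_r(s)-\int h\,dq|<\theta$.

Let $q'=s\otimes r$. Since $r^\circ$ has marginal $q^\circ$, the measure $q'$ has marginal $q$ and satisfies (3.1) at all cuts. Lightness below $\eta$ comes from $s$, and lightness at $\eta$ comes from the Claim.

**Proof of (B).** Given $D$, let $A_q$ be the largest set, modulo $q$-null sets, that is a countable union of Borel sets $A$ with $q|A\in D$. Let $\ell(q)$ be the supremum of $q'(A_{q'})$ over the paddings $q'$ of $q$. This is a functional, because $D$ is closed under absolute continuity and padding. Its $\mathcal U$-limit is forced to be 1.

So by (A), for any $e$ and $\theta$, any $q$ has an $e$-extension $q'$ in which $A_{q'}$ covers all but $\theta$ of the mass. This persists under further light extensions. Complete a fusion that treats each $D$ infinitely often, with $\theta\to0$. ∎

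**Corollary 4.2.** Each $P_\lambda$ preserves $\omega_1$ and is $\omega^\omega$-bounding, and $P$ is $\aleph_2$-cc. Each $\dot T_\xi$ is special in $V^P$. The names $\dot T_\xi$ can be chosen so that every Aronszajn tree in $V^P$ is special.

*Proof.* By (B), every countable set of ordinals in the extension is covered by a countable set from $V$. A condition reading a member of $\omega^\omega$ can be restricted to a positive set on which the reading function is pointwise bounded.

By CH, $|P_\xi|\le\aleph_1$ for $\xi<\omega_2$. Given $\langle p_\alpha:\alpha<\omega_2\rangle$, pressing down on cofinality $\omega_1$ gives $\alpha<\alpha'$ with $p_\alpha{\restriction}\alpha=p_{\alpha'}{\restriction}\alpha'$ and $p_\alpha\in P_{\alpha'}$. Then $p_\alpha\otimes p_{\alpha'}$ is a common extension.

Fix $\xi$ and $u\in U$. Densely many $p$ have height above $u$ at $\xi$, with $p{\restriction}\xi$ reading ${\downarrow}u$. On a $(0,n,\varepsilon)$-good piece, with $n$ above the colour of $u$, the set $y\cap{\downarrow}u$ is infinite with probability at most $\varepsilon$. So it is almost surely finite, and $p$ forces that $X_\xi\cap{\downarrow}u$ is finite.

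The set $X_\xi$ is closed. Its heights are unbounded, as one sees by padding and then completing a constant fusion. So for a club $C$ of levels, every $t\in T_\xi$ on these levels has some $(t,k)\in X_\xi$. The map $t\mapsto(k,|X_\xi\cap{\downarrow}(t,k)|)$ specializes these levels. To specialize the whole tree, assign to a node the value of its projection to the last level in $C$ at or below it, if there is one, together with its index in an enumeration of its interval of levels.

Finally, each standard tree in $V^P$ has a $P_\xi$-name for some $\xi<\omega_2$, and is Aronszajn in every intermediate model containing it. There are $\aleph_2$ nice names, so the usual bookkeeping applies. ∎

Fix such a bookkeeping. For each $\xi$, fix a $P$-name $\mathrm{sp}_\xi$ for a function $U\to\omega$ that is injective on the chains of the order given by $\dot T_\xi$. From now on, $\lambda=\omega_2$.

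## 5. A convexity lemma

A *score* is a function $W:P\to[0,\infty)$ with $W(q)\le\|q\|$ which is monotone, subadditive and positively homogeneous on each box.

**Lemma 5.1.** Let $W_1,W_2$ be scores, $\|p\|=1$, $e=(E,n,\varepsilon)$ and $\theta>0$. Suppose both scores are at least $1-\theta$ on every $e$-extension of $p$. Then $p$ has an $e$-extension $p'$ with the following property.

If $q\preceq p'$ has marginal at most $Mp'$, then for each $i\in\{1,2\}$ and $\varepsilon'>0$ there is an $(E,n,\varepsilon')$-extension $q'$ of $q$ with
$$W_i(q')>\|q\|-2M\theta.$$

*Proof.* Identify conditions with their paddings. By Lemma 2.3 they form, together with 0, the positive cone of a vector lattice of signed measures. Let $v_i(q)$ be the limit superior of $W_i$ along the directed set of paddings of $q$. Then $\sigma\mapsto v_i(\sigma^+)$ is sublinear. It is at least $1-\theta$ on the convex set $\mathcal L$ of $e$-extensions of $p$.

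The Mazur–Orlicz theorem [9] says that a sublinear function on a real vector space has a linear minorant with the same infimum on a given nonempty convex set. So there are linear $\ell_i$ with $\ell_i\ge1-\theta$ on $\mathcal L$ and $\ell_i(\sigma)\le v_i(\sigma^+)$ for all $\sigma$. In particular $0\le\ell_i(q)\le v_i(q)$ for conditions $q$, so the $\ell_i$ are functionals.

Take $\mathcal U$ from Lemma 4.1(A) for $E$. Let $p'$ be an $(E,n,\varepsilon/2)$-extension of $p$ that reads $\lim_{\mathcal U}\ell_i$ by $h_i$, for both $i$. All $(E,n,\varepsilon/2)$-extensions of $p'$ lie in $\mathcal L$, so (A) gives $\int h_i\,dp'\ge1-\theta$.

For $q$ as in the statement, $\int h_i\,dq\ge\|q\|-M\theta$. By (A), some $(E,n,\varepsilon')$-extension of $q$ has $\ell_i$, and hence $v_i$, greater than $\|q\|-2M\theta$. A suitable padding of it is the required $q'$. ∎

## 6. Plans

Fix $p^*$ and $\tau$ as in Theorem 2, with $\|p^*\|=1$, and a large regular $\chi$. A *model* is a countable $N\prec H(\chi)$ containing the iteration, the relation "$q$ is an $e$-extension of $p$", and $\tau$.

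Informally, a plan is a way to force one more ordinal into $\tau$. It runs a fusion through a model, and then makes one extension whose thin sets are recorded by labels.

### Rich fusions

A fusion of probability measures $\langle p_m\rangle$, with parameters $e_m=(F_m,n_m,\varepsilon_m)$, is *rich for $N$* if:

- all $p_m$ and $e_m$ belong to $N$;
- its limit has height $N\cap\omega_1$ at every coordinate in $N\cap\omega_2$;
- whenever $\mathcal S\in N$ contains $p_m$ for all large $m$, there are arbitrarily large $m$ such that $\mathcal S$ contains every $e_m$-extension of $p_m$.

Rich fusions exist, starting from any probability condition in $N$ and with arbitrarily small total cost. Pad at infinitely many stages. Devote infinitely many other stages to each $\mathcal S\in N$, choosing $p_{m+1}\notin\mathcal S$ there whenever possible. Tails of rich fusions are rich.

### Bundles

A *bundle above* a limit ordinal $\delta$, at coordinate $\xi$, is a sequence $\mathbf B=\langle\mathbf B(o):o<\omega\rangle$ of thin subsets of $U^{\ge\delta}$, all but finitely many of them empty. Write $\bigcup\mathbf B$ for their union. We attach two finite objects to $\mathbf B$.

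- Its *pattern* is the set of pairs $\big(\text{colour of }u,\ \{o:\mathbf B(o)\text{ meets }{\downarrow}u\}\big)$, for those $u\in U$ for which the second entry is nonempty.
- Let $D=\pi_\delta(\bigcup\mathbf B)$, and let $\gamma<\delta$ be least such that projection to level $\gamma$ is injective on $D$. The *signature* consists of $\gamma$ and the set of pairs $(\text{projection of }t\text{ to level }\gamma,\ \mathrm{sp}_\xi(t))$ for $t\in D$.

If bundles above $\delta<\delta'$ have the same signature, their unions are orthogonal. Otherwise there are $t\in D$ and $t'\in D'$ with $t<t'$. These have the same projection to level $\gamma$, and hence the same value of $\mathrm{sp}_\xi$, which is impossible.

### Decorations

A *scheme* of length $n$ is a sequence $\sigma=\langle(E_j,\gamma_j):1\le j\le n\rangle$, where the $E_j\subseteq\omega_2$ are finite and increasing, and $\gamma_j<\omega_1$. Put $E_0=\emptyset$.

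A *labelling* for $\sigma$ is a tuple $f$ of countably valued Borel functions
$$f_{j,\zeta}=(o_{j,\zeta},d_{j,\zeta})\qquad(1\le j\le n,\ \zeta\text{ a cut of }E_j)$$
on some $\Omega_b$, with values in $\omega\times H(\omega_1)$, such that $f_{j,\zeta}(y)$ depends only on $y{\restriction}\zeta$. Let $f^k$ be the subtuple with $j\le k$.

A *decoration* of $\sigma$ at a countable limit ordinal $\delta$, greater than all $\gamma_j$, consists of a labelling $f$, an ordinal $\beta\in[\delta,\omega_1)$, and $P_\xi$-names $\mathbf B_{j,\xi}$ for bundles above $\delta$, for $\xi\in E_j$. Put
$$S^k_\xi(y)=\bigcup\{\mathbf B_{j,\xi}(o_{j,\xi+1}(y)):j\le k,\ \xi\in E_j\}.$$
A condition $\nu$ *obeys* the decoration if the following hold.

- **(D1)** $\nu\Vdash\beta\in\tau$.
- **(D2)** For each $\xi\in E_n$, the condition $\nu{\restriction}\xi$ forces that, for $\nu(\xi)$-almost every $y$, the sets $\mathbf B_{j,\xi}(o_{j,\xi+1}(y))$ for the various $j$ are pairwise disjoint subsets of $y$.
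- **(D3)** $\nu$ forces that $d_{j,\xi}(X)$ is the pattern of $\mathbf B_{j,\xi}$, for $\xi\in E_j$.
- **(D4)** $\nu$ forces that $d_{j,\omega_2}(X)$ lists the signatures of the bundles $\mathbf B_{i,\xi}$ and the sets $\pi_{\gamma_j}(\bigcup\mathbf B_{i,\xi})$, for $i<j$ and $\xi\in E_i$, in lexicographic order of $(i,\xi)$.

### Plans and their values

Let $\sigma$ have length $n$, and let $k\le n$. A *plan of type $(\sigma,k)$* consists of the following.

1. A model $N\ni\sigma$ and a rich fusion $\langle p_m\rangle$ for $N$, with $F_0\supseteq E_k$, $n_0\ge k$ and $\sum\varepsilon_m\le2^{-k}$. Let $p$ be its limit, not completed.
2. A decoration of $\sigma$ at $N\cap\omega_1$ whose labels take values in $N$, and a condition $\nu\preceq p$ obeying it.
3. Kernels $K^w$ from the box of $p$ to that of $\nu$, indexed by all tuples $w$ of the same shape as the values of $f^k$, such that:
   - $\nu|\{f^k=w\}\le pK^w$;
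   - for a single $\varepsilon<2^{-k}$, every $K^w$ is $(E_k,k,\varepsilon)$-light on $\nu$ off $S^k$;
   - the law of the block ending at $\zeta$ depends on $w$ only through $w_{k,\zeta}$. (For $k=0$ there is just one kernel.)

The *profile* of the plan is the family $(g_w)$, where $g_wp$ is the marginal of $\nu|\{f=w\}$ on the box of $p$. Thus $0\le g_w\le1$.

The plan is *for $q$* if $q$ and $p_0$ have the same box. In that case put $q^p=(dq/dp_0)\,p$, using the density of the absolutely continuous part of $q$. The map $q\mapsto q^p$ is additive and positively homogeneous, and the marginal of $q^p$ is at most $q$.

A *state* of length $n$ is a triple $(r,\sigma,w)$, where $r\in P$, the scheme $\sigma$ has length $n$, and $w$ is a labelling for $\sigma$ on the box of $r$. Its *value* is
$$\inf_{z\in H(\chi)}\ \sup\int g_{w(x)}(x)\,dr^p(x).$$
The supremum is over plans of type $(\sigma,n)$ for $r$ with $z\in N$, and $\sup\emptyset=0$. The value is at most $\|r\|$.

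A *test* for $\sigma$ is a family $R=(R_w)$, indexed by the possible values of labellings for $\sigma$. Each $R_w$ is a function into $[0,1]\cap\mathbb Q$ depending on finitely many bits of $x$, and only finitely many $R_w$ are nonzero. For a plan with profile $g$, let
$$\Gamma_R=\{x:g_w(x)\ge R_w(x)\text{ for all }w\}.$$
Define
$$W_{\sigma,k,R}(q)=\inf_{z\in H(\chi)}\ \sup\ q^p(\Gamma_R),$$
with the supremum over plans of type $(\sigma,k)$ for $q$ with $z\in N$.

A model containing a countable sequence contains its terms. So both infima are directed and attained. It follows that $W_{\sigma,k,R}$ is a score, being a directed infimum of suprema of positive linear functions.

Fix a function $\mathbf z(\sigma,k,R,q)$ selecting a $z$ at which the second infimum is attained. Both $W$ and $\mathbf z$, as functions of all four arguments, belong to $H(\chi)$. This gives the following reflection principle.

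**(R)** Suppose a plan of type $(\sigma,k)$ starts at $p_0$, and its model contains $\mathbf z$ and $R$. Then $W_{\sigma,k,R}(p_0)\ge p(\Gamma_R)$.

Indeed, that model contains $\mathbf z(\sigma,k,R,p_0)$.

**Lemma 6.1.** The state of length 0 with condition $p^*$ has positive value.

*Proof.* Take $z$ attaining the infimum, a model $N\ni z,p^*$, and a rich fusion from $p^*$ with total cost $\le1$. Extend the completion of its limit $p$ to a condition $\nu$ forcing some $\beta\ge N\cap\omega_1$ into $\tau$. If $\nu$ has marginal $gp$, multiply it by $\min(1,1/g)$. With $K$ the conditional law of $\nu$ given $x$, we obtain a plan for which the integral is $\|\nu\|>0$. ∎

## 7. The main step

**Lemma 7.1.** Let $(r,\sigma,w)$ be a state of length $n$ and value $>c>0$. Let $\sigma'$ be any scheme of length $n+1$ extending $\sigma$. Then there are a state $(r',\sigma',w')$ of value $>c$, a kernel $\kappa$, and a decoration of $\sigma'$ with labelling $w'$, such that:

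1. $r'\preceq r$ and $r'\le r\kappa$;
2. $r'$ obeys the decoration, and $(w')^n=w$ holds $r'$-almost everywhere;
3. $\kappa$ is $(E_n,n,5\cdot2^{-n})$-light on $r'$ off $S^n$.

*Proof.* From one plan we construct two. The first produces the new labels. The second takes the new labels as input and reproduces them. We then carry out a copy of the first, and use copies of the second to show that the new state has value $>c$.

**Step 1: choosing a plan.** Take a plan of type $(\sigma,n)$ for $r$, with $W,\mathbf z,\sigma'\in N$, such that $\int g_{w(x)}(x)\,dr^p>c$. Use the notation of §6 for it, and put $\delta=N\cap\omega_1$. In Steps 1–3, $y$ is a point of the space of $\nu$, and $x$ is its restriction to the box of $p$.

Restrict $\nu$ to $\{f(y)=w(x)\}$. Its marginal is now at most $p$. Choose $M\ge1$ and then a rational $\theta>0$ so that, with $\varphi=\min(dr/dp_0,M)$,
$$\int\varphi\,d\nu-9M\theta>c.\tag{7.1}$$

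**Step 2: new labels.** We extend the decoration to $\sigma'$. In doing so we replace $\nu$, finitely many times, by an $(E_n,n,\varepsilon')$-extension, and compose the kernels $K^w$ with the corresponding kernel. We take the costs $\varepsilon'$ so small that the total cost remains below $2^{-n}$.

First extend $\nu$ to read the list required by (D4) for $j=n+1$. This defines $d_{n+1,\omega_2}$.

Now treat the cuts $\zeta$ of $E_{n+1}$ in decreasing order. If $\zeta\in E_{n+1}$, the bundle $\mathbf B_{n+1,\zeta}$ will have been defined at the cut $\zeta+1$. In that case replace $\nu$ by $s\otimes\nu$, where $s\in P_\zeta$ is a light extension of $\nu{\restriction}\zeta$ reading its pattern. This defines $d_{n+1,\zeta}$. At the remaining cuts put $d_{n+1,\zeta}=0$. Put $o_{n+1,0}=0$.

For a block $[\eta,\zeta)$, let $Z$ consist of $x$ and all labels attached to cuts above $\zeta$. We choose $o=o_{n+1,\zeta}$, a Borel function of $y{\restriction}\zeta$, so that it determines all other labels attached to $\zeta$ and so that
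$$\Delta_\zeta=\int\big\|\nu(Z\in\cdot\mid y{\restriction}\zeta)-\nu(Z\in\cdot\mid\mathcal G_\zeta)\big\|\,d\nu<\frac{\theta}{\text{number of blocks}}.\tag{7.2}$$
Here $\mathcal G_\zeta$ is the $\sigma$-algebra generated by $y{\restriction}\eta$, $x{\restriction}\zeta$ and $o$.

This is possible for the following reason. Since $\nu\preceq p$ and the labels are countably valued, the law of $Z$ given $y{\restriction}\zeta$ has a density with respect to a reference law depending only on $x{\restriction}\zeta$. The reference law is the $p$-conditional law of $x$ times a probability measure charging every label value. The density of the law of $Z$ given $\mathcal G_\zeta$ is the corresponding conditional expectation of this density, and $\Delta_\zeta$ is the $L^1$ distance between the two. By martingale convergence, $\Delta_\zeta\to0$ as $o$ records more and more bits of $y{\restriction}\zeta$. Any further refinement of $o$ at most doubles $\Delta_\zeta$, because conditional expectation is a contraction.

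If the block is $\{\xi\}$ with $\xi\in E_{n+1}$, use this freedom and Lemma 2.2 to make every set $\{o=i\}$ $(\delta,n+1,2^{-n-2})$-good for $\nu$. Let $S_i$ name a witnessing thin set, empty if the piece is null. On $\{o=i\}$ the set $S^n_\xi(y)$ is constant; call it $S^n_{\xi,i}$. Choose a finite cutoff $I_\xi$, and put
$$\mathbf B_{n+1,\xi}(i)=S_i\setminus S^n_{\xi,i}\quad(i<I_\xi),\qquad\mathbf B_{n+1,\xi}(i)=\emptyset\quad(i\ge I_\xi).$$
Choose the cutoffs so that the events $\{o_{n+1,\xi+1}\ge I_\xi\}$ have total mass $<\theta$.

Later stages of the recursion only extend coordinates below $\eta$. They add information that is conditionally independent of all the old variables, given the old $y{\restriction}\eta$. So they change neither $\Delta_\zeta$ nor the goodness just arranged.

All new label values are finite objects belonging to $N$. We now have a plan of type $(\sigma',n)$. Continue to call its condition $\nu$, and write $f$ and $g$ for its labelling and profile. With $v$ ranging over values of the new labelling,
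$$\sum_v g_v\le1,\qquad g_v(x)=0\text{ unless }v^n=w(x),\qquad\sum_v\int\varphi g_v\,dp=\int\varphi\,d\nu.\tag{7.3}$$

**Step 3: reproducing the labels.** Define an $E_{n+1}$-adapted kernel $K_+^v$ as follows. It samples the block $[\eta,\zeta)$ from its $\nu$-conditional law given $y{\restriction}\eta$, $x{\restriction}\zeta$, and the event that $o_{n+1,\zeta}$ has the value prescribed by $v$. Where that event has conditional probability zero, it pads.

Under $\nu$ itself, we can first sample $(x,f(y))$ and then sample the blocks in order. The block $[\eta,\zeta)$ is then drawn from its law given $(\mathcal G_\zeta,Z)$, whereas $K_+^v$ draws it from its law given $\mathcal G_\zeta$. The mean distance between these two laws is $\Delta_\zeta$. Indeed, both quantities equal the distance between the true joint law and the one in which the block and $Z$ are conditionally independent over $\mathcal G_\zeta$. Replacing the block laws one at a time, (7.2) gives
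$$\sum_v\big\|\,\nu|\{f=v\}-(g_vp)K_+^v\,\big\|<\theta.$$

Let $\nu_v$ be the infimum of the two measures $\nu|\{f=v\}$ and $(g_vp)K_+^v$. Choose a finite set $J$ of values $v$, all respecting the cutoffs, with $\sum_{v\in J}\|\nu_v\|>\|\nu\|-2\theta$. Put
$$\nu^+=\sum_{v\in J}\frac1{g_v(x)}\,\nu_v .$$
This is a finite measure, nonzero by (7.1), and $\nu^+\ll\nu$. Moreover $\nu^+|\{f=v\}\le pK_+^v$.

Redefine the law of a block $\{\xi\}$, for $\xi\in E_{n+1}$, to be padding when the prescribed index is at least $I_\xi$. This does not affect any $v\in J$. For an index $i<I_\xi$, that law is $\nu(\xi)(\,\cdot\mid y^{<\delta},o=i)$, and $S^{n+1}_\xi(y)\supseteq S_i$ on $\{o=i\}$. So goodness shows that $K_+^v$ is $(E_{n+1},n+1,2^{-n-2})$-light on $\nu^+$ off $S^{n+1}$. For the set $Y$ in Definition 3.1, remove from $\{o=i\}$ the null set lying over the exceptional values of $y^{<\delta}$.

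Thus $\nu^+$ and $K_+$, with any sufficiently late tail of the fusion, form a plan of type $(\sigma',n+1)$. Its profile $g^+$ satisfies
$$\sum_v\int g_v(1-g_v^+)\,dp=\|\nu\|-\sum_{v\in J}\|\nu_v\|<2\theta.\tag{7.4}$$

**Step 4: reflection.** Approximate finitely many of the functions $g_v$ and $g^+_v$ in measure by rational step functions, and lower the approximations slightly. This gives tests $R,R^+\in N$ such that, in the respective plans,
$$p(\Gamma_R),\ p(\Gamma_{R^+})>1-\theta,\qquad\sum_v\int|g_v-R_v|\,dp<\theta,\qquad\sum_v\int|g^+_v-R^+_v|\,dp<\theta.$$
We may also arrange that $\sum_vR_v\le1$ everywhere. By (7.4),
$$\sum_v\int R_v(1-R_v^+)\,dp<4\theta.\tag{7.5}$$

Put $W_1=W_{\sigma',n,R}$ and $W_2=W_{\sigma',n+1,R^+}$. The set of conditions on which both scores are at least $1-\theta$ belongs to $N$. By (R), applied to tails of the fusion, it contains $p_m$ for all large $m$. By richness, it contains all $e_m$-extensions of $p_m$ for some $m$, which we take so large that the box of $p_m$ contains all bits used by $R$ and $R^+$.

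Let $p'$ be the $e_m$-extension of $p_m$ given by Lemma 5.1. Note that $p'$ and $p$ both have marginal $p_m$.

**Step 5: carrying out a copy.** Let $q=\varphi p'$, so $q\preceq r$. By Lemma 5.1, there is an $(E_n,n,2^{-n})$-extension $q_1$ of $q$ with $W_1(q_1)>\|q\|-2M\theta$. Choose a plan of type $(\sigma',n)$ for $q_1$, written with tildes, such that the measure
$$\mu=q_1^{\tilde p}\,|\,\tilde\Gamma_R$$
has mass $>\|q\|-2M\theta$. The marginal of $\mu$ on the box of $p'$ is at most $q$. Define
$$r_1=\sum_v 1_{\tilde\Gamma_R}(x)\,1_{\{v^n=w(x)\}}\,\frac{dq_1}{d\tilde p_0}(x)\,\frac{R_v(x)}{\tilde g_v(x)}\ \tilde\nu|\{\tilde f=v\},$$
where $x$ is now the restriction to the box of $\tilde p$, and $0/0=0$.

Under $r_1$, the pair $(x,\tilde f)$ has law $1_{\{v^n=w(x)\}}R_v(x)\,d\mu(x)$. By (7.3) and the choice of $R$,
$$\|r_1\|\ge\int\varphi\sum_{v^n=w(x)}R_v\,dp-2M\theta\ \ge\int\varphi\,d\nu-3M\theta.\tag{7.6}$$
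Since $r_1\ll\tilde\nu$, it is a condition obeying the decoration of the new plan. It concentrates on $\{dq_1/d\tilde p_0>0\}$, so $r_1\preceq q_1\preceq p'$. Its marginal is at most $Mp'$.

By Lemma 5.1 again, $r_1$ has an $(E_n,n,2^{-n})$-extension $r'$ with $W_2(r')>\|r'\|-2M\theta$. Put $w'=\tilde f$, and use the decoration of the new plan. Then conclusion 2 holds.

For every $z$ there is a plan of type $(\sigma',n+1)$ for $r'$, with $z$ in its model, whose profile dominates $R^+$ on a part of mass $>\|r'\|-2M\theta$. So, by (7.5), (7.6) and (7.1), the value of $(r',\sigma',w')$ is at least
$$\int R^+_{w'}\,dr'-2M\theta\ \ge\ \|r_1\|-4M\theta-2M\theta\ \ge\ \int\varphi\,d\nu-9M\theta\ >\ c.$$

Finally, let $\kappa$ be the composition of five kernels:

- the kernel from $p_0$ to $p'$;
- the kernel from $q$ to $q_1$;
- the kernel from $\tilde p_0$ to $\tilde p$;
- the kernel $x\mapsto\tilde K^{w(x)}_x$;
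- the kernel from $r_1$ to $r'$.

We have $\varphi p_0\le r$, $(dq_1/d\tilde p_0)\tilde p_0\le q_1$, and $R_v\le\tilde g_v$ on $\tilde\Gamma_R$. Hence $r'\le r\kappa$.

The fourth kernel is $E_n$-adapted, because $w_{n,\zeta}(x)$ depends only on $x{\restriction}\zeta$. It is $(E_n,n,2^{-n})$-light on $r'$ off $S^n$: intersect the conull sets for the countably many values of $w$. The other four kernels are $(E_n,n,2^{-n})$-light on $r'$. This proves conclusions 1 and 3. ∎

## 8. Proofs of the theorems

Start with the state of Lemma 6.1, and fix $c>0$ below its value. A *run* is a sequence of states $(r_m,\sigma_m,w_m)$ obtained by repeated application of Lemma 7.1. Step $m$, from $r_m$ to $r_{m+1}$, provides a kernel $\kappa_m$ and a decoration at some $\delta_m$, with ordinal $\beta_m$ and bundles $\mathbf B^m_{j,\xi}$ for $j\le m+1$.

We require that $\gamma_{m+1}$ exceed all heights in the box $a_m$ of $r_m$, and all earlier $\beta_i$. We choose $E_{m+1}$ to contain $E_m$ and the first $m+1$ elements of the supports of each of $a_0,\dots,a_m$, in enumerations fixed in advance. Every finite run can be continued with $\beta_m$ arbitrarily large, since $\beta_m\ge\delta_m>\gamma_{m+1}$.

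**Lemma 8.1.** The conditions in an infinite run have a common extension.

*Proof.* We have $\|r_m\|>c$, so we are in the setting of Lemma 3.2. Let $r$ be the limit. We verify $(*)$.

Fix $\xi,n,\varepsilon$. Let $k\ge n$ be so large that $\xi\in E_k$ and $20\cdot2^{-k}\le\varepsilon$. Work in a $P_\xi$-extension whose generic filter contains a condition $s\preceq r{\restriction}\xi$. We omit the subscript $\xi$ from bundles, and consider only those $j$ with $\xi\in E_j$.

A label, once introduced, keeps its value almost surely at all later steps. In particular, the index $o_j(y)=o_{j,\xi+1}(y)$ does not depend on the step. By (D3) and (D4), we also have:

- **(a)** The bundles $\mathbf B^m_j$, for $m\ge j-1$, have the same pattern.
- **(b)** The sets $\bigcup\mathbf B^m_j$, for $m\ge j$, are pairwise orthogonal.
- **(c)** For $i>j$, the set $\pi_{\gamma_i}(\bigcup\mathbf B^m_j)$ is the same for all $m\ge i-1$.

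Here (b) follows from equality of signatures. Each instance of (a)–(c) is forced by some $r_l$ and concerns only $P_\xi$-names, so it is forced by $r_l{\restriction}\xi$, and hence by $s$.

Let $Y$ be an $r(\xi)$-conull Borel set on which the indices agree across steps, (D2) holds for every step, and the restrictions of $y$ lie in the sets witnessing the lightness of all $\kappa_m$ with $m\ge k$. Let $o=(o_j)_{j\le k}$. For a value $o$ attained on $Y$, put
$$S_o=\bigcup_{j\le k}\ \bigcup_{m\ge k}\mathbf B^m_j(o_j),$$
and otherwise put $S_o=\emptyset$. Then $S_{o(y)}\subseteq y^{\ge a_k(\xi)}$ on $Y$.

*The set $S_o$ is thin.* Fix $j\le k$. By (b), the union over $m$ has no infinite chain. Its heights are below $\sup_i\gamma_i$. Given a level $\alpha$ below this supremum, choose $i>j$ with $\gamma_i\ge\alpha$. By (c), the terms with $m\ge i-1$ together have finite projection to level $\alpha$. The finitely many other terms are thin.

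*The remainder is light.* Let $\mathrm{Hit}_m(u)$ be the event that ${\downarrow}u$ contains a node of $y$ which was added at step $m$ and lies outside $\bigcup_{j\le m}\mathbf B^m_j(o_j(y))$. Suppose $m\ge k$ and $u$ has colour $<n$. By Lemma 7.1(3), for every $x$,
$$(\kappa^\xi_{k,\infty})_x\big(Y\cap\mathrm{Hit}_m(u)\big)\le5\cdot2^{-m}.\tag{8.1}$$

Fix such a $u$. For each $j>k$, by (b), there is at most one $m\ge j$ for which $\bigcup\mathbf B^m_j$ meets ${\downarrow}u$. If there is one, (a) gives a node $u_j$ of the same colour as $u$ such that
$$\{i:\mathbf B^m_j(i)\text{ meets }{\downarrow}u\}=\{i:\mathbf B^{j-1}_j(i)\text{ meets }{\downarrow}u_j\}.$$
Otherwise put $u_j=u$. The nodes $u_j$ do not depend on $y$.

Suppose $y\in Y$ and $y^{\ge a_k(\xi)}\setminus S_{o(y)}$ meets ${\downarrow}u$. Then either $\mathrm{Hit}_m(u)$ holds for some $m\ge k$, or $\mathbf B^m_j(o_j(y))$ meets ${\downarrow}u$ for some $m\ge j>k$.

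In the second case, $\mathbf B^{j-1}_j(o_j(y))$ meets ${\downarrow}u_j$. By (D2), this set consists of nodes of $y$ added at step $j-1$, and it is disjoint from $\bigcup_{i\le j-1}\mathbf B^{j-1}_i(o_i(y))$. So $\mathrm{Hit}_{j-1}(u_j)$ holds.

By (8.1), the total probability is at most $2\sum_{m\ge k}5\cdot2^{-m}=20\cdot2^{-k}\le\varepsilon$. This proves $(*)$, so $\hat r$ is a condition below every $r_m$. ∎

**Proof of Theorem 2.** Build a tree by attaching a finite run to each node. Attach the initial state to the empty sequence. Given the run attached to $\langle\beta_0,\dots,\beta_{m-1}\rangle$, there are uncountably many possible values of $\beta_m$. For each of them, fix one continuation and attach it to $\langle\beta_0,\dots,\beta_m\rangle$.

This tree is wide. A branch in $V$ gives an infinite run. By Lemma 8.1 the run has a common extension, which by (D1) forces every $\beta_m$ into $\tau$. ∎

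**Proof of Theorem 1.** By Corollary 4.2, $P$ preserves cardinals and forces that $\mathfrak d=\aleph_1$ and every Aronszajn tree is special.

In $V$, use ♢ to fix sets $\mathcal T_\delta\subseteq\delta^{<\omega}$ such that every $\mathcal T\subseteq\omega_1^{<\omega}$ satisfies $\mathcal T\cap\delta^{<\omega}=\mathcal T_\delta$ for stationarily many $\delta$. For limit $\delta$, let $A_\delta$ be the range of an increasing branch of $\mathcal T_\delta$ cofinal in $\delta$, if there is one. Otherwise let $A_\delta$ be any cofinal subset of $\delta$ of type $\omega$.

If $\mathcal T$ is wide, then for club many $\delta$ every node of $\mathcal T\cap\delta^{<\omega}$ has successors cofinal in $\delta$. So some $A_\delta$ is the range of a branch of $\mathcal T$. By Theorem 2, any condition forcing that $\tau\subseteq\omega_1$ is uncountable has an extension forcing $A_\delta\subseteq\tau$ for some $\delta$. Thus $\langle A_\delta\rangle$ is a ♣-sequence in $V^P$.

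Counting names gives $2^{\aleph_0}\le\aleph_2$. CH fails, since ♣ and CH would give ♢ and hence a Suslin tree. ∎

The hypotheses of Theorem 1 hold in $L$. Therefore, if ZFC is consistent, ♣ does not imply the existence of a Suslin tree.
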